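# Betti Numbers of K-semistable Fano Cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the total Betti number of a compact Sasaki–Einstein manifold $M$ of dimension $2n-1$ is at most $C_n\operatorname{Vol}(M)^{2-n}$, and that the exponent is optimal in every dimension. We obtain this from a bound for the local intersection cohomology of an arbitrary K-semistable Fano cone in terms of its normalized volume. We also find the optimal exponents for K-semistable Fano varieties, and for affine varieties which degenerate to a K-semistable cone.

**Contents.** 1. Introduction. 2. Preliminary. 3. Isotropy groups. 4. Functions of small degree. 5. Multiplicities of holonomic modules. 6. Bounding Betti numbers. 7. Examples.

## 1. Introduction

All varieties are defined over $\mathbb C$, and cohomology has complex coefficients. A basic question about Einstein manifolds is how far the volume controls the topology. Under nonnegative sectional curvature, the Betti numbers are bounded by a function of the dimension [Gro81]. This fails for positive Einstein metrics, whose Betti numbers can grow as the volume tends to zero. In real dimension four, a lower bound on the volume leaves finitely many diffeomorphism types [CN15].

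In Kähler and Sasakian geometry, K-stability gives a qualitative answer in every dimension. K-semistable Fano varieties with volume bounded from below form a bounded family [Jia20], and so do K-semistable Fano cones [XZ24]. Their Betti numbers are therefore bounded by some function of the dimension and the volume. However, boundedness does not say how fast this function grows.

Quantitative results are known for particular invariants and classes. The order of the local fundamental group is at most a constant divided by the normalized volume [XZ21]. For toric singularities, Moraga and Süß [MS21] prove a bound of the same shape for the Euler characteristic of a crepant resolution. For Fano threefolds, H. Liu [Liu26] bounds the Picard number by the Cartier index and $c_1c_2$. We are not aware of an earlier polynomial bound for all Betti numbers in arbitrary dimension. In this paper we determine the exact order of growth.

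### 1.1 Fano cones and Sasaki–Einstein manifolds

For a closed point $o$ of a variety $X$, let
$$\beta(o,X)=\sum_i\dim\mathcal H^i(\mathrm{IC}_X)_o$$
be the total dimension of the local intersection cohomology. If $o$ is an isolated singularity, this is half of the total Betti number of the link. We write $\widehat{\operatorname{vol}}(o,X)$ for the normalized volume of a klt singularity.

**Theorem 1.1.** *For every $n\ge2$ there is a constant $C_n$ such that every $n$-dimensional K-semistable Fano cone $o\in X$ satisfies*
$$\beta(o,X)\le C_n\cdot\widehat{\operatorname{vol}}(o,X)^{2-n}.$$

The singularity need not be isolated, and the Reeb vector need not be rational.

**Corollary 1.2.** *Every compact connected Sasaki–Einstein manifold $M$ of dimension $2n-1\ge3$ satisfies*
$$\sum_i b_i(M)\le C_n\cdot\operatorname{Vol}(M)^{2-n}.$$

The exponent is optimal in both statements, and K-semistability cannot be dropped (Section 7). Our constants involve those in two theorems of Birkar, and we do not compute them.

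We prove Theorem 1.1 in three steps. Each concerns a *klt cone*, by which we mean a klt variety $X=\operatorname{Spec}R$ of dimension $n\ge2$, where $R=\bigoplus_{m\ge0}R_m$, $R_0=\mathbb C$, and the induced $\mathbb G_m$-action is faithful. We use the following notation:

- $o$ is the vertex;
- $v$ is the valuation given by the grading, and $A=A_X(v)$ is its log discrepancy;
- $r$ is the largest order of the stabilizer of a point of $X\setminus\{o\}$.

We call the grading *nearly minimizing* if $A^n\operatorname{vol}(v)\le2\,\widehat{\operatorname{vol}}(o,X)$.

Stability enters only in the first step.

**Theorem A.** *If the grading is nearly minimizing, then $r\le C_n\,A/\widehat{\operatorname{vol}}(o,X)$.*

The second step is an effective freeness theorem.

**Theorem B.** *On any klt cone, the homogeneous functions of degree $m$ with $0<m\le C_n\,r$ have no common zero other than $o$.*

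The bound is linear in the largest order of a stabilizer. The least common multiple of these orders, which may be much bigger, does not appear. To achieve this we run the Angehrn–Siu argument on the projective closure of the cone instead of on its base, and we bound the degrees of log canonical centers by [Bir23]. Passing to the projective closure is also a key step in [XZ24].

The third step turns degree bounds into topological ones.

**Theorem C.** *Every Gorenstein klt cone satisfies $\beta(o,X)\le C_n\operatorname{vol}(v)\,A\,(A+r)^{n-1}$.*

Here we map $X$ to $\mathbb A^n$ and regard the intersection complex as a module over the Weyl algebra. This module lies inside the function field of $X$, so its multiplicity can be estimated by counting functions with bounded poles, as in Bernstein's proof of holonomicity of localizations [Ber72]. One coordinate of the map comes from a bounded complement. Its small degree improves the exponent in Theorem 1.1 from $1-n$ to $2-n$.

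### 1.2 Fano varieties

Applying these results to anticanonical cones gives a global statement.

**Theorem 1.3.** *Let $V$ be a klt Fano variety of dimension $m$, and assume that at every point the local Cartier index of $K_V$ is at most $r$. Then*
$$\sum_i\dim IH^i(V)\le C_m\,r^m(-K_V)^m.$$
*If $V$ is K-semistable, then*
$$\sum_i\dim IH^i(V)\le C_m\big((-K_V)^m\big)^{1-m}.$$

When $V$ has quotient singularities, these are bounds for the ordinary Betti numbers.

### 1.3 Deformations of cones

The method also applies to affine varieties which have a given cone at infinity, such as the Milnor fibre of a weighted homogeneous hypersurface.

**Theorem 1.4.** *Let $X=\operatorname{Spec}R$ be a Gorenstein klt cone with a nearly minimizing grading. Let $Y$ be an affine variety whose coordinate ring has an exhaustive multiplicative filtration $F_0\subset F_1\subset\cdots$ with associated graded ring $R$. Then*
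$$\sum_i\dim IH^i(Y)\le C_n\cdot\widehat{\operatorname{vol}}(o,X)^{1-n}.$$

The exponents in Theorems 1.3 and 1.4 are optimal as well.

Section 2 collects the results that we quote. Theorems A and B are proved in Sections 3 and 4. Section 5 contains the estimate for holonomic modules, and Section 6 deduces Theorem C and the remaining statements. Examples are given in Section 7.

## 2. Preliminary

**Notation and conventions.** For singularities of pairs we follow [Kol97]. We write $a\lesssim b$ if $a\le Cb$ for a positive constant $C$ depending only on the dimension. We put $R_{\le m}=\bigoplus_{j\le m}R_j$, and define $R_{<m}$ and $R_{\ge m}$ similarly.

### 2.1 Cones

We recall some standard facts about a klt cone $X=\operatorname{Spec}R$; see [Kol04]. We have
$$\operatorname{vol}(v)=\lim_{m\to\infty}\frac{n!\,\dim R_{<m}}{m^n}.$$
The map $X\setminus\{o\}\to S=\operatorname{Proj}R$ is a Seifert $\mathbb G_m$-bundle. Let $\Delta_S$ be its branch divisor. Then $(S,\Delta_S)$ is a klt log Fano pair, and $L=-(K_S+\Delta_S)$ satisfies
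$$L^{n-1}=A^{n-1}\operatorname{vol}(v).\tag{1}$$
Every effective $D\sim_{\mathbb Q}L$ pulls back to $\frac Am\operatorname{div}(g)$ for some $m>0$ and $g\in R_m$. The pair $(S,\Delta_S+cD)$ is lc if and only if $(X,c\frac Am\operatorname{div}(g))$ is lc away from $o$.

The valuation $v$ is the order along a Kollár component isomorphic to $S$. That is, there is a projective birational morphism $\tilde X\to X$ with exceptional divisor $S$, such that $(\tilde X,S)$ is plt and $-(K_{\tilde X}+S)$ is relatively ample.

The projective closure of $X$ is $\bar X=\operatorname{Proj}R[z]$, where $\deg z=1$. It is klt, and $H=\{z=0\}$ is an ample $\mathbb Q$-Cartier prime divisor with complement $X$. We have
$$H^0(\bar X,mH)=R_{\le m},\qquad H^n=\operatorname{vol}(v),\qquad K_{\bar X}+H\sim_{\mathbb Q}-AH.\tag{2}$$

Suppose a point of $H$ corresponds to an orbit with stabilizer of order $k$. Then there are homogeneous $g,g'$, nonzero on that orbit, with $\deg g'-\deg g=k$. The function $z^kg/g'$ is a local equation of $kH$. Hence
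$$\text{near each point of }\bar X,\ kH\text{ is Cartier for some }1\le k\le r.\tag{3}$$

### 2.2 Normalized volume

For an $n$-dimensional klt singularity $x\in(W,\Delta)$, the normalized volume [Li18] is
$$\widehat{\operatorname{vol}}(x,W,\Delta)=\inf_wA_{W,\Delta}(w)^n\operatorname{vol}(w),$$
where $w$ runs over the valuations centered at $x$. Divisorial valuations suffice. We use the following properties.

- **(V1)** [Liu18] For every $\mathfrak m_x$-primary ideal $\mathfrak a$, we have $\widehat{\operatorname{vol}}(x,W,\Delta)\le\operatorname{lct}_x(W,\Delta;\mathfrak a)^n\operatorname{mult}(\mathfrak a)$.
- **(V2)** [LiuX19] We have $\widehat{\operatorname{vol}}(x,W,\Delta)\le n^n$.
- **(V3)** [XZ21] Under a finite crepant Galois cover of degree $k$ with a single point over $x$, the normalized volume is multiplied by $k$.
- **(V4)** [LX20] Under such a cover, a Kollár component $S$ pulls back to a Kollár component, and $A(\operatorname{ord}_S)^n\operatorname{vol}(\operatorname{ord}_S)$ is multiplied by $k$. A K-semistable Kollár component attains the infimum above.

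A *Fano cone* is an affine klt variety with a good torus action and a Reeb vector $\xi$. It is K-semistable if and only if $\operatorname{wt}_\xi$ attains the infimum [LX18]. The function $\xi\mapsto A(\operatorname{wt}_\xi)^n\operatorname{vol}(\operatorname{wt}_\xi)$ is continuous and invariant under scaling. Approximating $\xi$ by a rational vector, we see that a K-semistable Fano cone has a nearly minimizing grading.

### 2.3 Results from birational geometry

We need the following cases of two theorems of Birkar.

**Theorem 2.1** ([Bir19, Theorem 1.8]). *There is $N=N(n)$ with the following property. If $\tilde W\to W$ extracts a Kollár component $S$ over an $n$-dimensional klt singularity $x\in W$, then over a neighborhood of $x$ there is $B\ge0$ such that $(\tilde W,S+B)$ is lc and $N(K_{\tilde W}+S+B)\sim0$.*

**Theorem 2.2** ([Bir23, Theorem 1.1]). *There is $m=m(g)$ with the following property. Let $W$ be a terminal projective variety of dimension $g$. Let $P$ be an effective, nef and big $\mathbb Q$-divisor whose nonzero coefficients are at least $1$, such that $P-K_W$ is pseudo-effective. Then $|mP|$ defines a birational map. In particular $P^g\ge m^{-g}$.*

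Let $W$ be a projective klt variety, $p\in W$ a closed point, and $\Gamma$ an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor. We say that $\Gamma$ *cuts out* an irreducible subvariety $G\ni p$ if $(W,\Gamma)$ is lc near $p$, its non-klt locus equals $G$ near $p$, and it has a unique lc place with center $G$.

**Theorem 2.3.** *Let $H$ be an ample $\mathbb Q$-divisor on $W$, and let $\Gamma\sim_{\mathbb Q}tH$. Assume either that $\Gamma$ cuts out $G$, or that $\Gamma=0$ and $G=W$. Suppose $g=\dim G>0$.*

1. *(Subadjunction; see [Kol07, §8.6].) On the normalization $G^\nu$ there is $\Delta\ge0$ with $K_{G^\nu}+\Delta\sim_{\mathbb Q}(K_W+\Gamma+H)|_{G^\nu}$.*
2. *(The Angehrn–Siu step with tie breaking; [AS95], [Kol97, §6], [Kol07, §8.7].) If $s>0$ is rational and $(sH)^g\cdot G>g^g$, then some $\Gamma'\sim_{\mathbb Q}t'H$ with $t'\le t+s+1$ cuts out a subvariety $G'\ni p$ with $\dim G'<g$.*

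Finally, the summation formula for multiplier ideals on $\mathbb Q$-Gorenstein varieties [Tak06] gives, for ideals vanishing at a klt point $x$,
$$\operatorname{lct}_x(\mathfrak a+\mathfrak b)\le\operatorname{lct}_x(\mathfrak a)+\operatorname{lct}_x(\mathfrak b).\tag{4}$$

### 2.4 Intersection cohomology

We refer to [dCM09] and [HTT08] for the following facts.

- **(I1)** Let $\pi\colon W'\to W$ be a finite surjective morphism of varieties. Then $\pi_*\mathrm{IC}_{W'}$ is the intermediate extension of a local system on a dense open set, and it contains $\mathrm{IC}_W$ as a direct summand.
- **(I2)** Let $W$ be the affine cone over a projective variety $V$ with respect to a very ample line bundle. The stalk of $\mathrm{IC}_W$ at the vertex is the primitive part of $IH^*(V)$. By hard Lefschetz, $\sum_i\dim IH^i(V)\le(\dim V+1)\,\beta(o,W)$.
- **(I3)** Let $M$ be the regular holonomic $\mathcal D$-module corresponding to a perverse sheaf $\mathcal P$ on $\mathbb A^n$. Up to shifts, the Koszul complex of $y_1,\dots,y_n$ on $M$ computes the costalk of $\mathcal P$ at $0$. The Koszul complex of $\partial_1,\dots,\partial_n$ computes $H^*(\mathbb A^n,\mathcal P)$.

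## 3. Isotropy groups

In this section $X$ is a klt cone with a nearly minimizing grading, and $\theta=\widehat{\operatorname{vol}}(o,X)$. The next lemma is an Izumi type inequality of the kind proved in [Zhu24]. We give a short proof.

**Lemma 3.1.** *Let $\alpha=1/(2^{n+1}n)$. For every $m>0$ and $0\ne g\in R_m$, the pair $(X,\alpha\frac Am\operatorname{div}(g))$ is lc.*

*Proof.* The non-lc locus is closed and $\mathbb G_m$-invariant, so it suffices to work at $o$. Let $c=\operatorname{lct}_o(g)$. Choose $l$ so divisible that $k=cl/A$ is an integer and $(R_{\ge l})^j=R_{\ge jl}$ for all $j\ge1$. Put $\mathfrak a=(g^k)+R_{\ge l}$. By (4),
$$\operatorname{lct}_o(\mathfrak a)\le\frac ck+\frac Al=\frac{2A}l.$$
Since $\mathfrak a^j\supset(g^{kj})+R_{\ge jl}$, we have
$$\dim R/\mathfrak a^j\le\dim R_{<jl}-\dim R_{<j(l-km)}.$$
Letting $j\to\infty$ gives $\operatorname{mult}(\mathfrak a)\le n\,km\,l^{n-1}\operatorname{vol}(v)$. Now (V1) yields
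$$\theta\le2^nn\cdot\frac{cm}A\cdot A^n\operatorname{vol}(v)\le2^{n+1}n\cdot\frac{cm}A\cdot\theta.$$
Thus $c\ge\alpha A/m$. $\square$

*Proof of Theorem A.* We compare local and global volumes on $S$, as in [Liu18, BJ20]. Let $p\ne o$ have stabilizer $\mu_k$, and let $s\in S$ be its image. Choose a homogeneous $h$ of positive degree with $h(p)=1$, and put $T=\{h=1\}$. The map $T\to S$ is crepant for $(S,\Delta_S)$, and $T/\mu_k\to S$ is étale at the image of $p$. By (V2) and (V3),
$$\widehat{\operatorname{vol}}(s,S,\Delta_S)\le(n-1)^{n-1}/k.\tag{5}$$

Let $w$ be a divisorial valuation centered at $s$. If $\tau^{n-1}\operatorname{vol}(w)<L^{n-1}$, a dimension count gives an effective $D\sim_{\mathbb Q}L$ with $w(D)\ge\tau$. By Lemma 3.1 the pair $(S,\Delta_S+\alpha D)$ is lc, so $\alpha\tau\le A_{S,\Delta_S}(w)$. It follows that
$$\alpha^{n-1}L^{n-1}\le\widehat{\operatorname{vol}}(s,S,\Delta_S).$$
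By (1) we have $L^{n-1}\ge\theta/A$. Together with (5), this gives $k\le\big(\frac{n-1}\alpha\big)^{n-1}A/\theta$. $\square$

## 4. Functions of small degree

In this section $X$ is any klt cone.

### 4.1 Degrees of log canonical centers

**Lemma 4.1.** *Let $p\in X$, and let $\Gamma\sim_{\mathbb Q}tH$ on $\bar X$. Assume that $\Gamma$ cuts out $G\ni p$, or that $\Gamma=0$ and $G=\bar X$. If $g=\dim G>0$, then*
$$\big((t+r)H\big)^g\cdot G\gtrsim1.$$

*Proof.* By Theorem 2.3(1) and (2), there is $\Delta\ge0$ with
$$K_{G^\nu}+\Delta\sim_{\mathbb Q}(t-A)H|_{G^\nu}.$$
Take a resolution of $G^\nu$ and run the MMP for its canonical divisor over $G^\nu$ [BCHM10]. We obtain $\mu\colon G'\to G^\nu$ such that $G'$ is $\mathbb Q$-factorial and terminal and $K_{G'}$ is $\mu$-nef. By the negativity lemma,
$$\mu^*(K_{G^\nu}+\Delta)-K_{G'}\ge0.$$

Let $H'$ be the pullback of $H$ to $G'$, and put $P=(t+r)H'$. Then $P$ is nef and big, and the two displays show that $P-K_{G'}$ is pseudo-effective. Since $p\notin H$, we have $G\not\subset H$, so $H'$ is an effective $\mathbb Q$-divisor. By (3) its nonzero coefficients are at least $1/r$. Hence those of $P$ are at least $1$, and Theorem 2.2 applies. $\square$

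### 4.2 Proof of Theorem B

Fix $p\in X\setminus\{o\}$, and start from $\Gamma=0$ and $G=\bar X$. By Lemma 4.1, we may apply Theorem 2.3(2) with $s\lesssim t+r$ whenever $\dim G>0$. Each application lowers $\dim G$ and multiplies $t+r$ by at most a dimensional constant. After at most $n$ steps we obtain $\Gamma\sim_{\mathbb Q}tH$ with $t\lesssim r$, such that $p$ is an isolated point of the non-klt locus of $(\bar X,\Gamma)$.

Choose a homogeneous function $g$ of some positive degree $l$ with $g(p)\ne0$. We need no bound on $l$. Let $D_g\sim lH$ be the closure of its divisor, and put
$$\Gamma_1=\Gamma+\frac AlD_g.$$
Near $p$ we have $\Gamma_1=\Gamma$. Since $v(\Gamma_1)\ge A$, the pair $(\bar X,\Gamma_1)$ is not klt at $o$. For $m=\lceil t\rceil$, the divisor
$$Q=mH-K_{\bar X}-\Gamma_1\sim_{\mathbb Q}(m+1-t)H$$
is ample.

Let $\mu\colon W\to\bar X$ be a log resolution of $(\bar X,\Gamma_1+H)$, and put
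$$\mathcal J=\mu_*\mathcal O_W(K_W+\lceil\mu^*Q\rceil)\subset\mathcal O_{\bar X}(mH).$$
Kawamata–Viehweg vanishing and its relative form give $H^1(\bar X,\mathcal J)=0$. On $X$, the sheaf $\mathcal J$ is the multiplier ideal of $\Gamma_1$. So the support of $\mathcal O_{\bar X}(mH)/\mathcal J$ contains $o$, and it has $p$ as an isolated point.

Consider the section of this quotient which is $1$ at $p$ and $0$ elsewhere. It lifts to a function $f\in R_{\le m}$ with $f(p)=1$ and $f(o)=0$. Some homogeneous component of $f$ of positive degree is then nonzero at $p$. Since $m\lesssim r$, this proves the theorem. $\square$

### 4.3 A function from a complement

**Lemma 4.2.** *If $X$ is Gorenstein, then $R_{NA}\ne0$, where $N=N(n)$ is as in Theorem 2.1.*

*Proof.* Apply Theorem 2.1 to $\tilde X\to X$, and let $B_X$ be the pushforward of $B$. Near $o$ we have $NB_X\sim-NK_X\sim0$, so $NB_X=\operatorname{div}(g)$ for some $g\in\mathcal O_{X,o}$. As $S$ is an lc place of $(X,B_X)$, we get $v(g)=NA$. The initial form of $g$ is a nonzero element of $R_{NA}$. $\square$

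## 5. Multiplicities of holonomic modules

### 5.1 The Bernstein multiplicity

Let $\mathcal A_n=\mathbb C\langle y_1,\dots,y_n,\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra, filtered by total degree. A holonomic module $M$ with a good filtration $M_j$ satisfies
$$\dim M_j=e(M)\frac{j^n}{n!}+O(j^{n-1}).$$
The multiplicity $e(M)$ does not depend on the good filtration, and it is additive in exact sequences. For $n=0$ it is the dimension of $M$. The next lemma is classical [Ber72, Bjö79]. We recall the proof because we need its quantitative form.

**Lemma 5.1.**

1. *Let $M$ be an $\mathcal A_n$-module with an exhaustive increasing filtration such that each $y_i$ and $\partial_i$ maps $M_j$ into $M_{j+1}$. If $\liminf_j n!\,j^{-n}\dim M_j\le c<\infty$, then $M$ is holonomic and $e(M)\le c$.*
2. *If $M$ is holonomic, the Koszul homology of $y_1,\dots,y_n$ on $M$ has total dimension at most $e(M)$. The same holds for $\partial_1,\dots,\partial_n$.*

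*Proof.* (1) A submodule generated by finitely many elements of $M_a$ has a good filtration whose $j$-th term lies in $M_{j+a}$. So it is holonomic of multiplicity at most $c$. Multiplicities are additive and are positive integers on nonzero modules. Hence ascending chains of such submodules stabilize, and $M$ is one of them.

(2) Let $K$ and $Q$ be the kernel and cokernel of $y_1$ on $M$, viewed as $\mathcal A_{n-1}$-modules. Let $M'$ be the submodule of elements killed by a power of $y_1$, and put $M''=M/M'$. A good filtration of $M$ induces good filtrations of $M'$ and $M''$.

By Kashiwara's lemma, $M'=\bigoplus_{i\ge0}\partial_1^iK$ and $y_1M'=M'$. Thus
$$\sum_{i\le j}\dim(K\cap M'_i)\le\dim M'_j,$$
and (1) gives $e(K)\le e(M')$. Also $Q=M''/y_1M''$, and $y_1$ is injective on $M''$. So the image of $M''_j$ in $Q$ has dimension at most $\dim M''_j-\dim M''_{j-1}$, and (1) gives $e(Q)\le e(M'')$. Therefore
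$$e(K)+e(Q)\le e(M).$$
The Koszul homology of $M$ lies in a long exact sequence with the Koszul homologies of $y_2,\dots,y_n$ on $K$ and on $Q$. We conclude by induction on $n$. For the last assertion, apply the automorphism $y_i\mapsto\partial_i$, $\partial_i\mapsto-y_i$, which preserves the filtration of $\mathcal A_n$. $\square$

### 5.2 The intersection module of a finite cover

**Proposition 5.2.** *Let $\bar Y$ be a normal projective variety of dimension $n$. Let $H$ be an ample $\mathbb Q$-Cartier prime divisor with $K_{\bar Y}+H\sim_{\mathbb Q}-AH$ for some $A\ge0$. Let $f_1,\dots,f_n$ be algebraically independent functions with $f_i\in H^0(\bar Y,d_iH)$, and put $d=\sum_id_i$.*

*Set $y_i=f_i$, and let $\pi\colon Y'\to\mathbb A^n$ be the normalization of $\mathbb A^n$ in $\mathbb C(\bar Y)$. Let $M$ be the $\mathcal A_n$-module corresponding to $\pi_*\mathrm{IC}_{Y'}$. Then $y_1$ is injective on $M$, and*
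$$e(M)\le3^n\,d^n\,H^n,\qquad e(M/y_1M)\le3^n\,d_1\,d^{n-1}H^n.$$

*Proof.* **Step 1.** We construct a filtered $\mathcal A_n$-module of functions. Put $\Omega=df_1\wedge\dots\wedge df_n$. The field $\mathbb C(\bar Y)$ is an $\mathcal A_n$-module, with
$$\partial_ig=\frac{df_1\wedge\dots\wedge df_{i-1}\wedge dg\wedge df_{i+1}\wedge\dots\wedge df_n}{\Omega}.\tag{6}$$
Write $\operatorname{div}(\Omega)=Z-(b+1)H$, where $Z\ge0$ does not contain $H$.

Let $z$ be a local equation of $H$ at its generic point. If $g$ has a pole of order at most $t$ along $H$, then $dg\in z^{-t}\Omega^1(\log H)$ there. This gives $b\le d$. Moreover $Z\sim_{\mathbb Q}(b-A)H$ is effective. Hence
$$0\le A\le b\le d.\tag{7}$$

For integers $t\ge0$ define
$$N_t=H^0\big(\bar Y,\ 2\lfloor t/d\rfloor Z+tH\big).$$
Clearly $y_iN_t\subset N_{t+d_i}$. We claim that $\partial_iN_t\subset N_{t+d}$.

Let $g\in N_t$ and $j=\lfloor t/d\rfloor$. We check the poles of (6) at each prime divisor.

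- Outside $Z+H$ there is no pole.
- Along a component of $Z$ with coefficient $a\ge1$, the form $dg$ has a pole of order at most $2ja+1$. So $\partial_ig$ has a pole of order at most $2ja+1+a\le2(j+1)a$.
- Along $H$, the order of the pole is at most $t+d-d_i-b\le t+d$.

This proves the claim. Thus $N=\bigcup_tN_t$ is an $\mathcal A_n$-submodule of $\mathbb C(\bar Y)$.

By (7), the divisor $2Z+dH$ is $\mathbb Q$-linearly equivalent to $cH$ with $0<c\le3d$. Since $N_t\subset H^0(\lceil t/d\rceil(2Z+dH))$, we get
$$\dim N_t\le(1+o(1))\,\frac{3^nH^n}{n!}\,t^n.\tag{8}$$

**Step 2.** We show that $M\subset N$. Let $U\subset\mathbb A^n$ be a dense affine open set over which $\pi$ is étale. By (I1), $M$ is the minimal extension of the connection $\pi_*\mathcal O_{\pi^{-1}(U)}$. Hence
$$M\subset\mathcal O(\pi^{-1}(U))\subset\mathbb C(\bar Y),$$
and $M$ has no nonzero quotient supported on a proper closed subset. In particular $y_1$ is injective on $M$.

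The module $N$ contains the coordinate ring of $\bar Y\setminus H$, which spans $\mathbb C(\bar Y)$ over $\mathbb C(y_1,\dots,y_n)$. So $M/(M\cap N)$ is a finitely generated $\mathcal A_n$-module which is torsion over $\mathbb C[y_1,\dots,y_n]$. Its support is a proper closed subset, so it vanishes.

**Step 3.** Put $M_t=M\cap N_t$. Lemma 5.1(1), applied to the filtration $(M_{jd})_j$, gives the first inequality by (8).

For the second, let $Q_t$ be the image of $M_t$ in $M/y_1M$. Since $y_1$ embeds $M_{t-d_1}$ into $M_t$, we have
$$\dim Q_t\le\dim M_t-\dim M_{t-d_1}.$$
Summing along an arithmetic progression with difference $d_1$ and using (8), we find
$$\liminf_{t\to\infty}\frac{\dim Q_t}{t^{n-1}}\le\frac{3^nd_1H^n}{(n-1)!}.$$
As $Q_{\lfloor t/d\rfloor d}\subset Q_t$, the same bound holds when $t$ runs over multiples of $d$. Now apply Lemma 5.1(1) to the $\mathcal A_{n-1}$-module $M/y_1M$ with the filtration $(Q_{jd})_j$. $\square$

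## 6. Bounding Betti numbers

### 6.1 Case of cones

*Proof of Theorem C.* By Lemma 4.2 there is $0\ne f_1\in R_{NA}$. By Theorem B there is $m\lesssim r$ such that $o$ is the only common zero of $R_1\oplus\dots\oplus R_m$. Let $f_2,\dots,f_n$ be general elements of this space. They need not be homogeneous.

The morphism $f=(f_1,\dots,f_n)\colon X\to\mathbb A^n$ has a finite fibre over $0$, containing $o$. So it is dominant, and it factors through the normalization $\pi\colon Y'\to\mathbb A^n$ in $\mathbb C(X)$. By Zariski's main theorem, $X\to Y'$ is an open immersion near $o$. Hence $(\mathrm{IC}_X)_o$ is a direct summand of $(\pi_*\mathrm{IC}_{Y'})_0$.

Since $\pi_*\mathrm{IC}_{Y'}$ is self-dual, its stalk and costalk at $0$ have the same total dimension. By (I3), this is the dimension of the Koszul homology of $y_1,\dots,y_n$ on the corresponding module $M$. As $y_1$ is injective, we may instead take the Koszul homology of $y_2,\dots,y_n$ on $M/y_1M$.

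By (2), Proposition 5.2 applies to $\bar X$, with $d_1=NA$ and $d=NA+(n-1)m$. Together with Lemma 5.1(2), it gives
$$\beta(o,X)\le e(M/y_1M)\le3^n\,NA\,d^{n-1}\operatorname{vol}(v)\lesssim\operatorname{vol}(v)\,A\,(A+r)^{n-1}.\qquad\square$$

*Proof of Theorem 1.1.* Choose a nearly minimizing grading of $X$, and put $\theta=\widehat{\operatorname{vol}}(o,X)$.

Let $k$ be the index of $K_X$ at $o$. Let $X'\to X$ be the index one cover defined by a homogeneous generator of $\omega_X^{[k]}$. After rescaling, the grading lifts and makes $X'$ a Gorenstein klt cone, whose vertex $o'$ is the only point over $o$. By (V3) and (V4), we have $\widehat{\operatorname{vol}}(o',X')=k\theta$, and the grading of $X'$ is nearly minimizing. By (I1), $\beta(o,X)\le\beta(o',X')$. Since $(k\theta)^{2-n}\le\theta^{2-n}$, we may assume that $X$ is Gorenstein.

Theorem A gives $r\lesssim A/\theta$, and (V2) gives $A\lesssim A/\theta$. By Theorem C,
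$$\beta(o,X)\lesssim A^n\operatorname{vol}(v)\,\theta^{1-n}\le2\,\theta^{2-n}.\qquad\square$$

*Proof of Corollary 1.2.* The metric cone over $M$, with its vertex added, is a K-semistable Fano cone $o\in X$. It satisfies
$$\widehat{\operatorname{vol}}(o,X)=n^n\,\frac{\operatorname{Vol}(M)}{\operatorname{Vol}(S^{2n-1})};$$
see [MSY08, CS18, LX18]. The singularity is isolated with link $M$, so $\beta(o,X)=\sum_{i<n}b_i(M)$. Now use Poincaré duality and Theorem 1.1. $\square$

### 6.2 Fano varieties and deformations

*Proof of Theorem 1.3.* Let
$$X=\operatorname{Spec}\bigoplus_{j\ge0}H^0(V,-jK_V).$$
This is a Gorenstein klt cone of dimension $m+1$, with $A=1$ and $\operatorname{vol}(v)=(-K_V)^m$. The orders of its stabilizers are the local Cartier indices of $K_V$. It is finite over the cone defined by a very ample multiple of $-K_V$. So (I1) and (I2) give
$$\sum_i\dim IH^i(V)\le(m+1)\,\beta(o,X).$$
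The first assertion follows from Theorem C.

If $V$ is K-semistable, then $v$ minimizes the normalized volume by (V4). Thus $X$ is a K-semistable Fano cone with $\widehat{\operatorname{vol}}(o,X)=(-K_V)^m$, and Theorem 1.1 gives the second assertion. $\square$

*Proof of Theorem 1.4.* Put $\theta=\widehat{\operatorname{vol}}(o,X)$. The Rees algebra $\mathcal R=\bigoplus_jF_jz^j$ satisfies $\mathcal R/z\mathcal R=R$. So it is finitely generated, normal and Gorenstein. Since $\omega_R\cong R(-A)$, we have $\omega_{\mathcal R}\cong\mathcal R(-A-1)$. Put $\bar Y=\operatorname{Proj}\mathcal R$ and $H=\{z=0\}$. Then $Y=\bar Y\setminus H$, and
$$H^0(\bar Y,jH)=F_j,\qquad H^n=\operatorname{vol}(v),\qquad K_{\bar Y}+H\sim-AH.$$

By Theorems A and B, there is $m\lesssim A/\theta$ such that $R$ is finite over the subalgebra generated by $R_{\le m}$. Lifting homogeneous module generators, we see that $\mathcal O(Y)$ is finite over the subalgebra generated by $F_m$. By Noether normalization, general $f_1,\dots,f_n\in F_m$ define a finite morphism $Y\to\mathbb A^n$.

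So $Y'=Y$ in Proposition 5.2. Combining that proposition with (I3) and Lemma 5.1(2), we obtain
$$\sum_i\dim IH^i(Y)\le e(M)\le(3nm)^n\operatorname{vol}(v)\lesssim\theta^{-n}A^n\operatorname{vol}(v)\le2\,\theta^{1-n}.\qquad\square$$

## 7. Examples

For $n=2$, Theorem 1.1 gives a constant bound, which is optimal. For $n\ge3$, one family shows that all our exponents are optimal.

**Example 7.1.** For $k\ge1$ let
$$X_k=\{x_1x_2=z_1^{2k}+\dots+z_{n-1}^{2k}\}\subset\mathbb A^{n+1},$$
with weights $(k,k,1,\dots,1)$. Then $A=n-1$, $\operatorname{vol}(v)=2/k$ and $r=k$.

By [LST22], the link of a Brieskorn–Pham singularity with exponents $a_0,\dots,a_n\ge2$ carries a Sasaki–Einstein metric, with Reeb vector proportional to the weights, if
$$1<\sum_i\frac1{a_i}<1+\frac n{\max_ia_i}.$$
After a linear change of coordinates, $X_k$ has exponents $(2,2,2k,\dots,2k)$, which satisfy this condition. So its link $M_k$ is Sasaki–Einstein, and
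$$\widehat{\operatorname{vol}}(o,X_k)=2(n-1)^n/k.$$

1. The number $b_{n-1}(M_k)$ is the multiplicity of the eigenvalue $1$ of the monodromy [MO70]. This is the number of tuples in $\{1,\dots,2k-1\}^{n-1}$ whose sum is divisible by $2k$. Hence
$$b_{n-1}(M_k)=\frac{(2k-1)^{n-1}+(-1)^{n-1}(2k-1)}{2k}\sim(2k)^{n-2}.$$
So the exponent in Theorem 1.1 and Corollary 1.2 is optimal.

2. Only two orbits in $X_k\setminus\{o\}$ can have a nontrivial stabilizer. So the quotient $V_k$ is a Kähler–Einstein Fano variety of dimension $m=n-1$ with isolated quotient singularities. Its local indices are at most $k$, and $(-K_{V_k})^m=2m^m/k$. Its primitive middle cohomology has dimension $b_{n-1}(M_k)\sim(2k)^{m-1}$. So both bounds in Theorem 1.3 are attained up to a constant.

3. The Milnor fibre $\{x_1x_2=1+\sum_iz_i^{2k}\}$ satisfies the hypothesis of Theorem 1.4 and has $b_n=(2k-1)^{n-1}$. So the exponent in that theorem is optimal. This part also works for $n=2$.

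**Example 7.2.** For general klt singularities, no function of the normalized volume bounds $\beta$. Consider the isolated five-dimensional singularities
$$W_k=\{x_1^2+x_2^2+x_3^2+x_4^2+z_1^k+z_2^k=0\},\qquad k\ge2.$$
Each degenerates isotrivially to the fixed klt singularity $\{x_1^2+\dots+x_4^2=0\}\times\mathbb A^2$. By lower semicontinuity [BL21], the numbers $\widehat{\operatorname{vol}}(0,W_k)$ are bounded away from zero. But the link of $W_k$ has $b_4=k-1$.
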